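\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lb}{\overline{L}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\Pb}{\overline{P}}
\newcommand{\Eb}{\overline{E}}
\newcommand{\Wb}{\overline{W}}
\newcommand{\Ob}{\overline{\mathcal{O}}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\ess}{e_{\mathrm{ess}}}
\newcommand{\ab}{e_{\mathrm{abs}}}
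\newcommand{\vol}{\widehat{\mathrm{vol}}}
\newcommand{\capa}{\mathrm{cap}}

\begin{document}

\title{Constant concave transforms and the arithmetic nef cone}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\paragraph{} Let $X$ be a smooth projective variety of dimension $n\ge 1$ over a number field $K$, and let $\Lb$ be a semipositive adelic line bundle on $X$ with $L$ ample. Zhang's theorem on successive minima \cite[Thm.~1.10]{Zha95} compares the normalized height $h(\Lb)$ of $X$ with the essential and absolute minima of the height function:
\begin{equation}\label{eq:zhang}
\ess(\Lb)\ \ge\ h(\Lb)\ \ge\ \frac{\ess(\Lb)+n\,\ab(\Lb)}{n+1}.
\end{equation}
As in \cite{BPRS19}, we call $\Lb$ \textit{quasi-canonical} if the three invariants agree. This is the hypothesis of the equidistribution theorem of Szpiro--Ullmo--Zhang, Chambert-Loir and Yuan \cite{SUZ97,Cha06,Yua08}. It is equivalent to the constancy of the Boucksom--Chen concave transform $G_{\Lb}$.

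\paragraph{} The condition is usually regarded as exceptional. The standard examples come from group laws, dynamical systems and sets of capacity one. For toric metrics, $G_{\Lb}$ is a sum of local concave functions, so a single Fubini--Study metric among the local components already makes \eqref{eq:zhang} strict. Yuan \cite{Yua09} constructed local concave transforms on an arbitrary variety, and Ye \cite{Ye26} proved that they compute $h(\Lb)$ up to a term independent of the metrics. This leaves the question of what the local metrics say about the rest of $G_{\Lb}$, and hence about arithmetic volumes and small points.

\paragraph{} We show that there is no local obstruction to equality in \eqref{eq:zhang}. On every $X$, the metrics at all places but one can be prescribed arbitrarily. Moreover, equality can be stable under perturbation. Every ample hermitian line bundle can be modified inside one small ball of $X(\CC)$ so that
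$$\ess(\Nb)=\ab(\Nb)=\frac{\Nb^{n+1}}{(n+1)N^n}$$
holds for all small smooth perturbations $\Nb$ of the result. Thus a piece of the boundary of the arithmetic nef cone is cut out by the single equation $\Nb^{n+1}=0$.

\subsection{Heights and concave transforms}\label{sec:transforms}

\paragraph{} Write $h_{\Lb}:X(\Kb)\to\R$ for the height function, and set
$$h(\Lb)=\frac{\Lb^{n+1}}{(n+1)L^n},\qquad \ab(\Lb)=\inf_{x}h_{\Lb}(x),\qquad \ess(\Lb)=\sup_{Y}\ \inf_{x\notin Y(\Kb)}h_{\Lb}(x),$$
where $Y$ runs over the proper closed subsets of $X$. A semipositive $\Lb$ is \textit{nef} if $\ab(\Lb)\ge 0$.

\paragraph{} Boucksom and Chen \cite{BC11} attach to $\Lb$ a concave function $G_{\Lb}$ on the Okounkov body $\Delta(L)$ with
$$\vol(\Lb)=(n+1)!\int_{\Delta(L)}\max\{G_{\Lb},0\}.$$
Its mean value is $h(\Lb)$. By Balla\"y \cite{Bal21,Bal24}, its supremum is $\ess(\Lb)$ and its infimum is $\ab(\Lb)$. Yuan's transform $c[\Lb]$ is a different concave function, which is a sum over the places of $K$. In our setting, Ye's result says that
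\begin{equation}\label{eq:ye}
h(\Lb)=\frac{n!}{L^n}\left(\int_{\Delta(L)}c[\Lb]-D(L)\right),
\end{equation}
where $D(L)$ depends only on $L$ and the flag, and is a N\'eron--Tate height when $n=1$.

\paragraph{} We say that $\Lb$ is \textit{strictly quasi-canonical} if
$$\inf_{x\in Y(\Kb)}h_{\Lb}(x)>h(\Lb)\qquad\text{for every proper closed subset }Y\subset X.$$
Taking $Y$ to be a closed point gives $\ab(\Lb)\ge h(\Lb)$, so such an $\Lb$ is quasi-canonical by \eqref{eq:zhang}. In addition, every sequence of points whose heights tend to $h(\Lb)$ is generic.

\subsection{Changing the metric at one place}

\paragraph{} For a continuous function $f$ on the analytic space $X_w$, let $\Lb(f)$ be obtained from $\Lb$ by multiplying its metric at $w$ by $e^{-f}$. Our first main result is:

\begin{theorem}\label{thm:one-place}
Let $\Lb$ be semipositive with $L$ ample, and let $v$ be any place of $K$. Then there is a semipositive, strictly quasi-canonical adelic line bundle $\Pb$ with underlying line bundle $L$ that has the same metric as $\Lb$ at every place other than $v$.

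More generally, let $S$ be a finite set of places not containing $v$, and let $\Phi\subset\bigoplus_{w\in S}C(X_w)$ be a compact set such that $\Lb(f)$ is semipositive for all $f\in\Phi$. Then $\Pb$ can be chosen so that $\Pb(f)$ is strictly quasi-canonical for all $f\in\Phi$.
\end{theorem}

\begin{corollary}\label{cor:measure}
Let $L$ be ample. For each archimedean place $w$, let $\mu_w$ be a smooth positive volume form of mass one on $X_w$. Then $L$ has a height function $h_{\Pb}>0$ with infimum $0$ such that, whenever $h_{\Pb}(x_k)\to 0$, the Galois orbits of the $x_k$ equidistribute to $\mu_w$ for each $w$.
\end{corollary}

\begin{corollary}\label{cor:closure}
Let $\Lb$ be nef with $L$ ample, and let $v$ be a place. Then there are nef adelic line bundles $\Pb_k$, equal to $\Lb$ away from $v$, such that $\Pb_k^{\,n+1}=0$ and $h_{\Pb_k}(x)\to h_{\Lb}(x)$ for every $x\in X(\Kb)$.
\end{corollary}

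\subsection{The case of hermitian line bundles}

\paragraph{} Let $\mathcal{X}$ be a projective model of $X$ over $O_K$. Let $\Lb$ be induced by a relatively ample line bundle on $\mathcal{X}$ with a smooth metric of strictly positive curvature. Assume that $\ab(\Lb)>0$, which can be arranged by scaling the metric. Fix smooth hermitian line bundles $\Mb_1,\dots,\Mb_r$ on $\mathcal{X}$. For $\eta>0$, let $B_\eta$ be the set of all
$$\Eb=t_1\Mb_1+\dots+t_r\Mb_r+\Ob(f),\qquad t_i\in\Q,\quad |t_i|\le\eta,\quad \|f\|_{C^2}\le\eta,$$
where $f$ is a smooth function on $\coprod_{w\mid\infty}X_w$. Our second main result is:

\begin{theorem}\label{thm:round}
Let $v$ be an archimedean place and $U\subset X_v$ a nonempty open set. There are $\eta>0$ and a continuous function $u\ge0$ supported in $U$ such that $\Pb=\Lb(-u)$ has the following properties.
\begin{enumerate}
\item The function $u$ is smooth outside a compact set of Hausdorff dimension zero, and $c_1(\Pb)_v\ge\frac12c_1(\Lb)_v$.
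\item $\Pb$ is nef and $\Pb^{n+1}=0$.
\item For every $\Eb\in B_\eta$, the bundle $\Nb=\Pb+\Eb$ is semipositive and strictly quasi-canonical. In particular, $\Nb$ is nef if and only if $\Nb^{n+1}\ge 0$, and
$$\vol(\Nb)=\max\{\Nb^{n+1},0\}.$$
\end{enumerate}
\end{theorem}

\paragraph{} On $\Pb+B_\eta$, formula \eqref{eq:ye} therefore expresses both minima and the arithmetic volume through Yuan's local transforms. For $n=1$, the intersection form is Lorentzian by the arithmetic Hodge index theorem. So the nef cone of every arithmetic surface, including $\PP^1_\Z$, has a round part of infinite dimension once continuous metrics are allowed.

\paragraph{} Quantitative equidistribution theorems normally contain an error term in the degree of the point; see for instance \cite{FRL06}. For a dynamical height this term cannot be dropped, because there are points of height zero. For $\Pb$ it is absent.

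\begin{corollary}\label{cor:discrepancy}
For $\Pb$ as in Theorem~\ref{thm:round}, there is a constant $C$ such that for every archimedean place $w$, every smooth $f$ on $X_w$ and every $x\in X(\Kb)$,
$$\left|\int f\,d\mu_{x,w}-\frac{1}{L^n}\int f\,c_1(\Pb)_w^n\right|\le C\,\|f\|_{C^2}\sqrt{h_{\Pb}(x)}.$$
Here $\mu_{x,w}$ is the probability measure carried by the Galois orbit of $x$.
\end{corollary}

\subsection{Other concave transforms}

\paragraph{} Denote by $\nu_{\Lb}$ the law of $G_{\Lb}$ for the normalized Lebesgue measure on $\Delta(L)$. It is the limit distribution of the normalized logarithmic successive minima of $H^0(X,mL)$. Call a compactly supported probability measure $\nu$ on $\R$ \textit{admissible} if $t\mapsto\nu([t,\infty))^{1/n}$ is concave for $t\le\max\mathrm{supp}\,\nu$. Every $\nu_{\Lb}$ is admissible, by the Brunn--Minkowski inequality. Up to closure there is no other restriction, even if only one metric may vary.

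\begin{theorem}\label{thm:laws}
Let $\Lb$ be semipositive with $L$ ample, let $v$ be a place, let $\nu$ be admissible and let $\eps>0$. Then there is a semipositive $\Lb'$, equal to $\Lb$ away from $v$, such that the $L^1$-Wasserstein distance from $\nu_{\Lb'}$ to $\nu$ is at most $\eps$.
\end{theorem}

\paragraph{} The proofs rest on one observation. By the first inequality in \eqref{eq:zhang}, the points of height noticeably below $h(\Lb)$ lie on a proper closed subset $Z$. In \S\ref{sec:local} we push the Monge--Amp\`ere mass at $v$ into wells of depth $\delta$ that avoid $Z$. This lowers $h(\Lb)$ by a fixed fraction of $\delta$ and leaves the heights on $Z$ unchanged. In \S\ref{sec:iteration} we repeat the step with slowly decreasing, summable depths, until $h(\Lb)$ has passed below the height of every point. The bounds of \S\ref{sec:bounds} make this uniform in compact families. The results above are deduced in \S\S\ref{sec:proofs} and~\ref{sec:laws}, and related work is discussed in Appendix~\ref{app:comparison}.

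\paragraph{} The method has two limitations. The metric at $v$ is only continuous, and we do not know whether Theorem~\ref{thm:round} can hold with $u$ smooth everywhere. Also, we realize $\nu$ exactly only when it is a Dirac mass.

\subsection{Notations and terminology}

\paragraph{} Varieties are geometrically integral. Line bundles are $\Q$-line bundles, written additively. Adelic metrics and semipositivity are as in \cite{Zha95}. Absolute values are normalized so that the product formula holds without weights; at a complex place, this squares the usual absolute values and norms. Heights and $G_{\Lb}$ are not divided by $[K:\Q]$.

\paragraph{} For a finite place $w$, $X_w$ is the Berkovich space of $X_{K_w}$. For an archimedean place it is the corresponding complex manifold, and at a real place all objects are required to be invariant under conjugation. We scale $dd^c$ so that $c_1(\Lb(f))_w=c_1(\Lb)_w+dd^cf$. For $f\in C(X_w)$ we have
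\begin{equation}\label{eq:point}
h_{\Lb(f)}(x)=h_{\Lb}(x)+\int f\,d\mu_{x,w}.
\end{equation}
If $\Nb$ and $\Nb(f)$ are semipositive and $N$ is ample, then
\begin{equation}\label{eq:energy}
h(\Nb(f))-h(\Nb)=\frac{1}{(n+1)N^n}\sum_{i=0}^n\int f\,c_1(\Nb(f))_w^i\,c_1(\Nb)_w^{n-i}.
\end{equation}
The measures on the right are positive, have mass $N^n$, and depend only on the metrics at $w$; see \cite{Cha06} for finite places.

\paragraph{} A \textit{Weil metric} on $L$ at $w$ is one for which $\max_i\|s_i\|=1$, for some sections $s_0,\dots,s_\ell$ of a multiple of $L_{K_w}$ without common zero. For $L$ ample, we call a metric at $w$ \textit{standard} if it is a Weil metric (for $w$ finite), or smooth with strictly positive curvature (for $w$ archimedean). The semipositive metrics on an ample $L$ are exactly the uniform limits of standard ones; see \cite[\S1.1]{Zha26}.

\section{Bounds on heights}\label{sec:bounds}

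\paragraph{} We first estimate how the height of $X$ changes when one summand of a line bundle is modified.

\begin{lemma}\label{lem:drop}
Let $u\ge0$ be continuous on $X_v$. Assume that $\Lb$, $\Lb(-u)$ and $\Mb$ are semipositive at $v$, and that $\Nb=\Lb+\Mb$ is semipositive with $N$ ample. Then
$$\frac{1}{(n+1)N^n}\int u\,c_1(\Lb(-u))_v^n\ \le\ h(\Nb)-h(\Nb(-u))\ \le\ \sup u.$$
\end{lemma}

\begin{proof}
The upper bound is immediate from \eqref{eq:energy}. For the lower bound, keep only the term $i=n$ and expand $c_1(\Lb(-u)+\Mb)_v^n$. All terms of the expansion are positive measures, and one of them is $c_1(\Lb(-u))_v^n$.
\end{proof}

\paragraph{} Call a set $\F$ of adelic line bundles \textit{precompact} if its members have the form $\sum_{i=1}^rt_i\Mb_i+\Ob(f)$, where the $\Mb_i$ are fixed, $t$ lies in a bounded subset of $\Q^r$, and $f$ lies in a compact subset of $\bigoplus_{w\in S}C(X_w)$ for a fixed finite set $S$.

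\begin{lemma}\label{lem:uniform}
Let $\Lb$ be an adelic line bundle with $L$ ample, and let $\F$ be a precompact set whose underlying line bundles are nef.
\begin{enumerate}
\item The numbers $\ab(\Nb)$ and $\ess(\Nb)$ are bounded for $\Nb\in\Lb+\F$.
\item For each $\eps>0$ there is a proper closed subset $Z\subset X$ such that
$$h_{\Nb}(x)\ge\ess(\Nb)-\eps\qquad\text{for all }\Nb\in\Lb+\F\text{ and }x\notin Z(\Kb).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Add a constant to $h_{\Lb}$ to obtain a function $H\ge1$. Every height function is $O(H)$. Hence for each $\eta>0$ there is a finite subset $\F_\eta\subset\F$ such that every $\Mb\in\F$ satisfies $|h_{\Mb}-h_{\Mb'}|\le\eta H$ for some $\Mb'\in\F_\eta$.

For $\Mb'\in\F_{1/4}$, the line bundle $\frac14L+M'$ is ample, so $\frac14H+h_{\Mb'}$ is bounded below. It follows that there is a constant $C_1>0$ with
$$\tfrac12H-C_1\le h_{\Nb}\le C_1H\qquad\text{for all }\Nb\in\Lb+\F.$$
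The essential minimum of $H$ is finite, so (1) follows. Let $C_2>0$ be an upper bound for the $\ess(\Nb)$.

Set $R=2(C_1+C_2+1)$ and $\eta=\eps/(3R)$. Where $H>R$, every $h_{\Nb}$ exceeds $C_2+1$. Such points satisfy (2) and have no effect on any of the essential minima. Where $H\le R$, each $h_{\Nb}$ is within $\eps/3$ of $h_{\Nb'}$ for some $\Nb'\in\Lb+\F_\eta$, and therefore $|\ess(\Nb)-\ess(\Nb')|\le\eps/3$. We may now take for $Z$ the Zariski closure of the finitely many non-dense sets $\{h_{\Nb'}<\ess(\Nb')-\eps/3\}$.
\end{proof}

\section{Local modifications}\label{sec:local}

\paragraph{} In this section $L$ is ample and carries a standard metric at $v$. We fix a proper closed subset $Z\subset X$ and real numbers $\delta>0$ and $0<\eps<1$.

\subsection{Finite places}

\begin{lemma}\label{lem:finite}
Assume that $v$ is finite. There is a continuous function $u:X_v\to[0,\delta]$, vanishing on $Z_v$, such that $\Lb(-u)$ is standard at $v$ and
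$$\int u\,c_1(\Lb(-u))_v^n\ge(1-\eps)\,\delta\,L^n.$$
\end{lemma}

\begin{proof}
The sections of $mL$ that define the metric give a finite morphism $X_{K_v}\to\PP^\ell_{K_v}$. Take the closures of the images of $X$ and $Z$ in $\PP^\ell$ over the valuation ring. Their special fibres $X'$ and $Z'$ have dimensions $n$ and at most $n-1$.

By graded prime avoidance, there are $n$ forms over the residue field whose common zero locus misses $Z'$ and meets $X'$ in a finite set. There is one more form that vanishes nowhere on this finite set. Raise these forms to powers of a common degree $k$ and lift them. We obtain sections $f_1,\dots,f_n$ and $f_0$ of $mkL_{K_v}$ with
$$\max_{0\le i\le n}\|f_i\|=1\ \text{ on }X_v,\qquad\max_{1\le i\le n}\|f_i\|=1\ \text{ on }Z_v.$$
Since $k$ may be taken arbitrarily large, we can find $a\in K_v$ such that $\delta'=-\frac{1}{mk}\log|a|_v$ lies in $[(1-\eps)\delta,\delta]$. Set
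$$u=-\frac{1}{mk}\log\max\{\|af_0\|,\|f_1\|,\dots,\|f_n\|\}.$$
Then $0\le u\le\delta'$, and $u=0$ on $Z_v$.

The metric of $\Lb(-u)$ is the Weil metric of the finite morphism $(af_0:f_1:\dots:f_n)$ to $\PP^n$. Its measure is therefore supported on the preimage of the Gauss point. At such a point $\|af_0\|=\|f_1\|=\dots=\|f_n\|$. This forces $\|f_0\|=1$, and hence $u=\delta'$. So the integral equals $\delta'L^n$.
\end{proof}

\subsection{Archimedean places}

\paragraph{} At an archimedean place the modification can be localized. Diameters refer to a Riemannian metric on $X_v$ fixed once and for all.

\begin{lemma}\label{lem:arch}
Assume that $v$ is archimedean. Put $\omega=c_1(\Lb)_v$, and let $U\subset X_v$ be a nonempty open set. There are a smooth function $u:X_v\to[0,\delta]$ with compact support in $U\setminus Z_v$ and an open set $U'\Subset U$ such that:
\begin{enumerate}
\item $\omega'=\omega-dd^cu$ is strictly positive;
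\item $u\ge(1-\eps)\delta$ on $U'$, and $\int_{U'}\omega'^n\ge(1-\eps)\int_U\omega^n$;
\item $U'$ is a finite union of sets whose diameters $d_i$ satisfy $\sum_id_i^{\,\eps}\le\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $0<\eta<1/4$ with $(1-\eta)^{2n+1}\ge1-\eps$. Each point of $U\setminus Z_v$ is the centre of a holomorphic chart $z$ on which
$$(1-\eta)\,\omega\le dd^c|z|^2<\omega.$$
The small coordinate balls $\{|z|\le r\}$ have uniformly bounded eccentricity, and $Z_v$ has measure zero. By Vitali's covering theorem, for any $r_0>0$ there are finitely many disjoint such balls in $U\setminus Z_v$, of radii at most $r_0$, with total $\omega^n$-mass at least $(1-\eta)\int_U\omega^n$. At a real place we avoid the real points, which have measure zero, and choose the balls in conjugate pairs. We take $2r_0^2\le\eps\delta$.

Fix one of these balls $B=\{|z|\le r\}$. Let $\sigma(t)$ be a smooth nondecreasing function with $\sigma(t)\ge e^t$ and
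$$\sigma(t)=(1-\eta)r^2\ \text{ if }e^t\le(1-2\eta)r^2,\qquad \sigma(t)=e^t\ \text{ if }e^t\ge(1-\eta/2)r^2.$$
Let $\chi_0$ be its primitive with $\chi_0(\log r^2)=r^2$. Then $\chi_0(t)\le e^t$, with equality near $\log r^2$, and $\chi_0(t)\to-\infty$ as $t\to-\infty$. Define $t_1$ by
$$\chi_0(t_1)=-\delta+2r^2<0.$$
Since $\sigma\le r^2$ for $t\le\log r^2$, we have
\begin{equation}\label{eq:core}
t_1\le\log r^2+1-\delta/r^2.
\end{equation}
In particular $e^{t_1}\le r^2/e$, so $\sigma(t_1)=(1-\eta)r^2$.

Modify $\chi_0$ to the left of $t_1$ to obtain a smooth, convex, nondecreasing function $\chi$ that is constant for $t\le t_1-1$. Then $\chi\ge-\delta+r^2$, and still $\chi(t)\le e^t$. On $B$ put
$$u=|z|^2-\chi(\log|z|^2).$$
This function is smooth, takes values in $[0,\delta]$, and vanishes near $\partial B$. Do the same on each ball and extend by zero. On $B$ we have
$$\omega'=(\omega-dd^c|z|^2)+dd^c\chi(\log|z|^2)>0,$$
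which proves (1).

Let $B'=\{|z|^2<e^{t_1}\}$, and let $U'$ be the union of the $B'$. On $B'$ we have $u\ge\delta-2r^2\ge(1-\eps)\delta$. For a smooth radial potential $\psi(\log|z|^2)$, Stokes' theorem shows that the Monge--Amp\`ere mass of $\{|z|^2<e^t\}$ is a universal constant times $\psi'(t)^n$. Applying this to $\chi$ and to $e^t$, we get
$$\int_{B'}\omega'^n\ge\int_{B'}\left(dd^c\chi(\log|z|^2)\right)^n=(1-\eta)^n\int_B(dd^c|z|^2)^n\ge(1-\eta)^{2n}\int_B\omega^n.$$
Summing over the balls proves (2).

By \eqref{eq:core}, the diameter of $B'$ is $O(e^{-\delta/(2r^2)})$, with a constant depending only on $\omega$. Its $\eps$-th power is thus $o(r^{2n})$ as $r\to0$. The sum of $r^{2n}$ over the disjoint balls is bounded independently of $r_0$. So (3) holds when $r_0$ is small enough.
\end{proof}

\section{Lowering the height of the variety}\label{sec:iteration}

\paragraph{} We now show that the height of $X$ can be lowered to any value without creating new points below it. Fix the following data:
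\begin{itemize}
\item a place $v$, and a nonempty open set $U\subset X_v$, with $U=X_v$ if $v$ is finite;
\item an adelic line bundle $\Lb$ with $L$ ample, which is standard at $v$;
\item a precompact set $\F$ such that each $\Mb\in\F$ is semipositive at $v$ and each $\Lb+\Mb$ is semipositive;
\item a distinguished member $\Nb_*\in\Lb+\F$.
\end{itemize}
The underlying line bundles of the members of $\F$ are nef, and the degrees $N^n$ are bounded for $\Nb\in\Lb+\F$. Set
$$m_0=\int_Uc_1(\Lb)_v^n,\qquad\kappa=\frac{m_0}{2(n+1)\sup_{\Nb\in\Lb+\F}N^n}.$$
Since $0<m_0\le L^n\le N^n$, we have $0<\kappa<1$.

\begin{theorem}\label{thm:lowering}
Let $\tau<h(\Nb_*)$, and let $Z\subset X$ be a proper closed subset. There is a continuous function $u\ge0$ on $X_v$, supported in $U$ and vanishing on $Z_v$, such that $\Lb(-u)$ is semipositive at $v$ and the following hold.
\begin{enumerate}
\item We have $h(\Nb_*(-u))=\tau$, and for every $\Nb\in\Lb+\F$,
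$$h(\Nb(-u))\le h(\Nb)-\kappa\left(h(\Nb_*)-\tau\right).$$
\item For every proper closed subset $Y\subset X$ there is $\gamma>0$ such that, for all $\Nb\in\Lb+\F$ and $x\in Y(\Kb)$,
$$h_{\Nb(-u)}(x)\ge\min\left\{h_{\Nb}(x),\ h(\Nb(-u))+\gamma\right\}.$$
\item If $v$ is archimedean, then $u$ is smooth outside a compact set of Hausdorff dimension zero.
\end{enumerate}
\end{theorem}

\begin{proof}
Enumerate the countably many proper closed subsets of $X$ as $Y_0=Z,Y_1,Y_2,\dots$. We construct functions $u_0,u_1,\dots$ by induction. Write
$$\Lb_j=\Lb(-u_0-\dots-u_{j-1}),\qquad\Nb_j=\Nb(-u_0-\dots-u_{j-1})\quad(\Nb\in\Lb+\F),$$
and put $\Lambda_j=h(\Nb_{*,j})-\tau$. At each stage, $\Lb_j$ will be standard at $v$ and $\Lambda_j$ will be positive. Start with $U_0=U$ and $Z_{-1}=\emptyset$.

\medskip\noindent\textit{The inductive step.} Set
$$\delta_j=\kappa\Lambda_j/3,\qquad\eps_j=2^{-j-3}.$$
By Lemma~\ref{lem:uniform}(2) for $\Lb_j$ and the first inequality in \eqref{eq:zhang}, there is a proper closed subset $Z_j\supset Z_{j-1}\cup Y_j$ such that
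\begin{equation}\label{eq:generic}
h_{\Nb_j}(x)\ge h(\Nb_j)-\delta_j\qquad\text{for all }\Nb\in\Lb+\F\text{ and }x\notin Z_j(\Kb).
\end{equation}
Let $u_j$ be given by Lemma~\ref{lem:finite} or Lemma~\ref{lem:arch} for the data $(\Lb_j,Z_j,\delta_j,\eps_j)$. In the archimedean case we use the open set $U_j$, and let $U_{j+1}$ be the resulting set $U'$. Then $0\le u_j\le\delta_j$, the function $u_j$ vanishes on $(Z_j)_v$, and $\Lb_{j+1}$ is standard at $v$. In both cases,
$$\int u_j\,c_1(\Lb_{j+1})_v^n\ \ge\ (1-\eps_j)\,\delta_j\,m_0\prod_{i\le j}(1-\eps_i)\ \ge\ \tfrac12m_0\delta_j.$$
Lemma~\ref{lem:drop} now gives, for every $\Nb\in\Lb+\F$,
\begin{equation}\label{eq:step}
\kappa\delta_j\le h(\Nb_j)-h(\Nb_{j+1})\le\delta_j.
\end{equation}
For $\Nb=\Nb_*$ this reads
$$(1-\kappa/3)\Lambda_j\le\Lambda_{j+1}\le(1-\kappa^2/3)\Lambda_j.$$
So $\Lambda_{j+1}>0$, and the induction continues.

\medskip\noindent\textit{The limit.} The $\Lambda_j$ and $\delta_j$ decrease geometrically. Hence $u=\sum_ju_j$ converges uniformly, and $\Lb(-u)$ is semipositive at $v$. Each $u_j$ vanishes on $Z_v$, so $u$ does too. By Lemma~\ref{lem:drop}, $h(\Nb_j)\to h(\Nb(-u))$. In particular $h(\Nb_*(-u))=\tau$.

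Summing the upper bound in \eqref{eq:step} for $\Nb_*$ gives $\sum_{i\ge j}\delta_i\ge\Lambda_j$. Summing the lower bound for an arbitrary $\Nb$ then gives
\begin{equation}\label{eq:tail}
h(\Nb_j)-h(\Nb(-u))\ \ge\ \kappa\sum_{i\ge j}\delta_i\ \ge\ \kappa\Lambda_j=3\delta_j.
\end{equation}
The case $j=0$ completes the proof of (1).

\medskip\noindent\textit{Heights of points.} If $x\in Z_0(\Kb)$, then $u$ vanishes on the Galois orbit of $x$, so $h_{\Nb(-u)}(x)=h_{\Nb}(x)$. Suppose that $x$ lies in $Z_{j+1}$ but not in $Z_j$. Every $u_i$ with $i>j$ vanishes on its Galois orbit. By \eqref{eq:point}, \eqref{eq:generic} and \eqref{eq:tail},
$$h_{\Nb(-u)}(x)=h_{\Nb_{j+1}}(x)\ge h_{\Nb_j}(x)-\delta_j\ge h(\Nb_j)-2\delta_j\ge h(\Nb(-u))+\delta_j.$$
Since $Y_k\subset Z_k$ and the $\delta_j$ decrease, (2) holds for $Y_k$ with $\gamma=\delta_k$.

\medskip\noindent\textit{Regularity.} Let $v$ be archimedean. The function $u_j$ has compact support in $U_j$, and $U_{j+1}\Subset U_j$. So $u$ is supported in $U$, and the sum $\sum_ju_j$ is locally finite outside the compact set $\bigcap_j\overline{U_j}$. By Lemma~\ref{lem:arch}(3) and $\eps_j\to0$, this set has zero $s$-dimensional Hausdorff measure for every $s>0$.
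\end{proof}

\section{Quasi-canonical metrics}\label{sec:proofs}

\subsection{Prescribed metrics away from one place}

\begin{proof}[Proof of Theorem~\ref{thm:one-place}]
We may assume that $0\in\Phi$ and that $\Lb$ is standard at $v$. Take $\F=\{\Ob(f):f\in\Phi\}$, $\Nb_*=\Lb$ and $U=X_v$. The members of $\F$ are trivial at $v$, so Theorem~\ref{thm:lowering} applies.

By Lemma~\ref{lem:uniform}(1) and \eqref{eq:zhang}, the differences $h(\Nb)-\ab(\Nb)$ are bounded on $\Lb+\F$. The constant $\kappa$ does not depend on $\tau$. For sufficiently negative $\tau$, Theorem~\ref{thm:lowering}(1) therefore gives
$$h(\Nb(-u))<\ab(\Nb)\qquad\text{for all }\Nb\in\Lb+\F.$$
By part (2), every $\Nb(-u)$ is strictly quasi-canonical. Take $\Pb=\Lb(-u)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:measure}]
Choose a relatively ample model of $L$. By Yau's theorem \cite{Yau78}, choose smooth positive metrics with $c_1(\Lb)_w^n=L^n\mu_w$. Apply Theorem~\ref{thm:one-place} at a finite place, and scale the metric at that place so that $h(\Pb)=0$. Then $h_{\Pb}>0$, its infimum is $0$, and every sequence with heights tending to $0$ is generic. The equidistribution theorem \cite{Yua08} concludes the proof.
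\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closure}]
Standard metrics are dense among semipositive ones. So there is $f_k\in C(X_v)$ with $1/k\le f_k\le2/k$ such that $\Lb(f_k)$ is standard at $v$. Then $h(\Lb(f_k))\ge\ab(\Lb(f_k))>0$.

Enumerate the closed points of $X$. Apply Theorem~\ref{thm:lowering} to $\Lb(f_k)$, with $\F=\{0\}$, $\tau=0$, and $Z$ the set of the first $k$ points. The resulting $\Pb_k$ satisfies $\Pb_k^{\,n+1}=0$ by part (1), and it is nef by part (2). On $Z$, its height function differs from $h_{\Lb}$ by at most $2/k$.
\end{proof}

\subsection{The round part of the nef cone}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Choose $\eta_0>0$ such that $\frac12\Lb+\Eb$ is semipositive for all $\Eb\in B_{\eta_0}$. The set $\F=\frac12\Lb+B_{\eta_0}$ is precompact by the Arzel\`a--Ascoli theorem. Apply Theorem~\ref{thm:lowering} with $\frac12\Lb$ in place of $\Lb$, with $\Nb_*=\Lb$ and $\tau=0$. This is allowed because $h(\Lb)\ge e$, where $e=\ab(\Lb)>0$.

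Since $(\frac12\Lb)(-u)$ is semipositive, we have $c_1(\Pb)_v\ge\frac12c_1(\Lb)_v$. Together with Theorem~\ref{thm:lowering}(3), this proves (1). Next, $h(\Pb)=0<e$, so $\Pb$ is strictly quasi-canonical by Theorem~\ref{thm:lowering}(2). This proves (2) and shows that $\ess(\Pb)=0$.

As $L$ is ample and $h_{\Lb}\ge e$, there is a constant $C$ such that for all $\eta\le\eta_0$ and $\Eb\in B_\eta$,
$$|h_{\Eb}|\le C\eta\,h_{\Lb}\le C\eta\,(h_{\Pb}+\sup u).$$
For small $\eta$ it follows that
$$h(\Pb+\Eb)\le\ess(\Pb+\Eb)\le C\eta\sup u<(1-C\eta)\,e\le\ab(\Lb+\Eb).$$
By Theorem~\ref{thm:lowering}(2), $\Nb=\Pb+\Eb$ is strictly quasi-canonical. Thus $\ab(\Nb)=h(\Nb)$, and $G_{\Nb}$ is the constant $h(\Nb)$. The criterion for nefness and the volume formula follow from \S\ref{sec:transforms}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:discrepancy}]
We may assume that $\|f\|_{C^2}=1$. Put $\mu=c_1(\Pb)_w^n/L^n$. Since $c_1(\Pb)_w$ dominates a K\"ahler form, $\pm dd^cf$ is bounded by a fixed multiple of $c_1(\Pb)_w$. Expanding \eqref{eq:energy}, we get
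$$h(\Pb(tf))\ge t\int f\,d\mu-C't^2\qquad(|t|\le\eta),$$
with $C'$ independent of $f$. By Theorem~\ref{thm:round}(3), every point satisfies $h_{\Pb(tf)}(x)\ge h(\Pb(tf))$. Using both signs of $t$, we obtain
$$\left|\int f\,d\mu_{x,w}-\int f\,d\mu\right|\le\frac{h_{\Pb}(x)}{t}+C't\qquad(0<t\le\eta).$$
If $h_{\Pb}(x)\le\eta^2$, take $t=h_{\Pb}(x)^{1/2}$. Otherwise, bound the left side by $2$.
\end{proof}

\section{Other distributions}\label{sec:laws}

\paragraph{} Define the \textit{slope} of a nonzero section $s$ as $-\sum_w\log\|s\|_{w,\sup}$. By \cite[Thm.~A]{BC11}, for almost every $t$ the number $\nu_{\Lb}([t,\infty))$ is the limit of the proportion of $H^0(X,mL)$ spanned by sections of slope at least $mt$.

\begin{proof}[Proof of Theorem~\ref{thm:laws}]
Let $\Sigma=\{\alpha\in\R_{\ge0}^{n+1}:\sum\alpha_i=1\}$. For $s\in[0,1]$, let $g(s)$ be the largest $t\le\max\mathrm{supp}\,\nu$ with $\nu([t,\infty))\ge s^n$. By admissibility, $g$ is concave and continuous. Hence $\vartheta(\alpha)=g(1-\alpha_0)$ is a continuous concave function on $\Sigma$ with law $\nu$.

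By Theorem~\ref{thm:one-place} and a scaling at $v$, we may assume that $\ab(\Lb)=h(\Lb)=\eps$. By the arithmetic Nakai--Moishezon theorem \cite[\S1]{Zha95}, some multiple $mL$ is generated by sections $s_0,\dots,s_\ell$ whose sup norms are at most $1$ at all places and less than $1$ at the archimedean ones.

The image of $(s_0^k:\dots:s_\ell^k)$ has degree $O(k^n)$. So its Chow form is nonzero at some integer matrix $(a_{ij})$ with entries of size $O(k^n)$. Put $q=mk$ and
$$f_i=\sum_ja_{ij}s_j^k\in H^0(X,qL)\qquad(0\le i\le n).$$
These sections define a finite morphism $F:X\to\PP^n$. For large $k$, they have sup norm at most $1$ at every place.

Let $\Wb_0$ be $L$ with the Weil metrics of $f_0,\dots,f_n$. Let $\Wb_\vartheta$ be obtained from it by replacing the metric at $v$ with
$$\|\cdot\|'=\|\cdot\|\cdot\Big(\max_{\alpha\in\Sigma}\ e^{\vartheta(\alpha)}\prod_i\|f_i\|^{\alpha_i/q}\Big)^{-1}.$$
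Then $q\Wb_\vartheta$ is the pullback of a semipositive toric adelic line bundle with roof function $q\vartheta$. By the toric height formula \cite{BPS14} and the projection formula, $h(\Wb_0)=0$ and $h(\Wb_\vartheta)=\int t\,d\nu(t)$. Define $\Lb'$ to be $\Wb_\vartheta$ at $v$ and $\Lb$ at all other places.

We first bound $\nu_{\Lb'}$ from below. Choose $\deg F$ homogeneous elements $\sigma_j$ of the section ring of $qL$ that are linearly independent over $K[f_0,\dots,f_n]$. The products $f^b\sigma_j$ of degree $l$ are linearly independent, and their number is asymptotic to $\dim H^0(X,lqL)$. For $\Lb'$, the slope of $f^b\sigma_j$ is at least $q|b|\,\vartheta(b/|b|)-O(1)$. Therefore
$$\nu_{\Lb'}([t,\infty))\ge\nu([t,\infty))\qquad\text{for almost every }t.$$
It follows that the Wasserstein distance between the two measures is the difference of their means, which is $h(\Lb')-h(\Wb_\vartheta)$.

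Finally, $\Lb=\Wb_0(\varphi)$ with $\varphi_w=-\frac1q\log\max_i\|f_i\|_w\ge0$. By \eqref{eq:energy}, the difference $h(\Lb)-h(\Wb_0)=\eps$ is a sum of nonnegative local terms. The difference $h(\Lb')-h(\Wb_\vartheta)$ is the same sum with the term at $v$ omitted, so it is at most $\eps$.
\end{proof}

\appendix

\section{Comparison with other constructions}\label{app:comparison}

\subsection*{Toric varieties}

\paragraph{} For a semipositive toric metric, $G_{\Lb}$ is the sum of the local roof functions \cite{BPS14,BPS15}. Such a metric is quasi-canonical only if every roof function is affine; see also \cite{BPRS19}. The Fubini--Study metric on $\PP^n_\Q$ has a strictly concave roof function. By Theorem~\ref{thm:one-place}, it is nevertheless the archimedean component of an adelic metric with constant $G_{\Lb}$. Hence roof functions have no extension to concave functions attached to all semipositive local metrics whose sum is $G_{\Lb}$.

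\subsection*{Dynamical heights and prescribed measures}

\paragraph{} Quasi-canonical metrics were previously obtained from polarized dynamical systems \cite{Zha95}, from sequences of maps \cite{Kaw07}, from sets of capacity one \cite{Rum99}, and from one-parameter families \cite{BD11,DM20}. In these constructions the local metrics are dictated by the extra structure. See also \cite{KP26} on the absolute minimum of semipositive heights. Smith \cite{Smi24} determines which measures are limits of some sequence of Galois orbits of algebraic integers, and Zhang \cite{Zha26} characterizes the measures that come from nef curve classes. Corollary~\ref{cor:measure} is of a different kind, since it produces a height for which every minimizing sequence has the given limit.

\subsection*{Nagata's conjecture and convex integration}

\paragraph{} Conjectures of Nagata type predict that the nef cone of a very general blow-up of $\PP^2$ at ten or more points has a round part; see \cite{dF10}. Theorem~\ref{thm:round} is an arithmetic statement of this shape. Our function $u$ corresponds to an infinite sequence of blow-ups, so the result has no bearing on those conjectures. The replacement of a ball by a logarithmic well in Lemma~\ref{lem:arch} is the familiar link between ball packings and Seshadri constants \cite{MP94}. The iteration, and Corollary~\ref{cor:closure}, are modelled on Nash's passage from short embeddings to isometric ones \cite{Nas54}.

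\subsection*{Arithmetic capacity theory}

\paragraph{} For a compact set $E\subset\R$, the \textit{integer Chebyshev constant} $t_\Z(E)$ is the limit as $m\to\infty$ of the least value of $\|Q\|_E^{1/m}$, over nonzero $Q\in\Z[z]$ of degree at most $m$. The theorem of Hilbert and Fekete states that $t_\Z(E)\le\capa(E)^{1/2}$; it is the prototype of the first inequality in \eqref{eq:zhang}. Pritsker \cite{Pri05} found equality for certain complex lemniscates, whose capacities form a countable set. An explicit version of our iteration gives equality on the real line for every capacity.

\begin{proposition}
For every $0<c<1$ there is a compact set $E\subset[-2,2]$ with $\capa(E)=c$ and $t_\Z(E)=\sqrt{c}$.
\end{proposition}

\begin{proof}
Put $\delta_j=\frac14(\frac34)^j\log\frac1c$, so that $\sum_{i\ge j}\delta_i=4\delta_j$. We construct real polynomials $p_j$ of degree $d_j$ and set $E_j=p_j^{-1}([-1,1])$, starting from $p_0=z/2$. The Green function of $E_j$ is $g_j=g\circ p_j/d_j$, where $g$ is that of $[-1,1]$. For a nonconstant irreducible $P\in\Z[z]$ with leading coefficient $a_P$, set
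$$h_j(P)=\frac{1}{\deg P}\Big(\log|a_P|+\sum_{P(z)=0}g_j(z)\Big),\qquad\lambda_j=-\tfrac12\log\capa(E_j).$$

Only finitely many $P$ satisfy $h_j(P)<\lambda_j-\delta_j/2$. Indeed, the Hilbert--Fekete theorem gives a nonzero $Q\in\Z[z]$, of degree at most some $m$, with $\|Q\|_{E_j}\le e^{-m(\lambda_j-\delta_j/2)}$. For such a $P$, the Bernstein--Walsh inequality shows that the integer $a_P^m\prod_{P(z)=0}Q(z)$ has absolute value less than $1$. So $P$ divides $Q$. Let $\mathcal{P}_j$ be a finite set containing these polynomials, the set $\mathcal{P}_{j-1}$, and the first $j$ irreducible polynomials in a fixed enumeration. Since $h_0\ge0=\lambda_0$, we can take $\mathcal{P}_0=\emptyset$.

Let $T_k$ be the Chebyshev polynomial, and put
$$p_{j+1}=e^{kd_j\delta_j}\,(T_k\circ p_j-a),\qquad a\in[-\tfrac12,\tfrac12].$$
For large $k$ we have $E_{j+1}\subset E_j$, and so $g_{j+1}\ge g_j$. Comparing leading coefficients gives $\capa(E_{j+1})=e^{-\delta_j}\capa(E_j)$. We can choose $a$ at a distance bounded below, independently of $k$, from the values of $T_k\circ p_j$ at the roots of the members of $\mathcal{P}_j$. Since $g\circ T_k=kg$ and $|w|\le e^{g(w)}\le2|w|+1$, we get $g_{j+1}\ge g_j+\delta_j-O(1/k)$ at these roots. Fix $k$ so large that $h_{j+1}\ge h_j+\frac56\delta_j$ on $\mathcal{P}_j$.

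The set $E=\bigcap_jE_j$ has capacity $c$. For $P\in\mathcal{P}_{j+1}\setminus\mathcal{P}_j$ we have
$$\lim_ih_i(P)\ge\lambda_j-\tfrac12\delta_j+\tfrac56\cdot3\delta_j=\lambda_j+2\delta_j=-\tfrac12\log c.$$
The integral of $\log|P|$ against the equilibrium measure of $E_i$ equals $(h_i(P)-2\lambda_i)\deg P$. Sum this over the irreducible factors of a nonzero $Q\in\Z[z]$ and let $i\to\infty$. We obtain $\|Q\|_E\ge c^{(\deg Q)/2}$. Hence $t_\Z(E)\ge\sqrt c$, and equality follows from the Hilbert--Fekete theorem.
\end{proof}

\end{document}
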